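\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\QQ}{\mathsf{Q}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\Clear}{\textsc{Clear}}
\newcommand{\Trap}{\textsc{Trap}}
\newcommand{\Run}{\textsc{Run}}

\title{The Query Complexity of Local Search on Every Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the local search problem a graph is known, a function on its vertices is available through an oracle, and the goal is to find a vertex whose value is at most that of each neighbour. We determine the randomized and the quantum query complexity of this problem on every graph, with no assumption on the degrees, within a factor polylogarithmic in the number of vertices.

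The answer is the length of time for which a walker on the graph can stay unpredictable. Require that, given the past, each vertex has probability at most $j^{-a}$ of being visited more than $j$ time units from now. The longest possible duration of such a walk is the randomized complexity when $a=1$ and the quantum complexity when $a=2$. The matching algorithm is a recursive form of descent with a warm start.

Both complexities can be approximated within a polylogarithmic factor in polynomial time. Up to such factors, the randomized complexity $\RR$ and the quantum complexity $\QQ$ satisfy $\QQ^{3/2}\le \RR\le \QQ^2$ on every graph, and both exponents are optimal.
\end{abstract}

\section{Introduction}

A local search heuristic moves from a candidate solution to a better neighbouring one until no such move is left. The candidates and the allowed moves form a graph, and the number of evaluations needed to reach a local optimum depends heavily on this graph. On $n$ vertices, a randomized algorithm needs about $\log n$ evaluations for a path, about $\sqrt n$ for a sparse expander, and about $n$ for a star.

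For deterministic algorithms, this dependence has been understood since Llewellyn, Tovey and Trick \cite{LTT89} described it through vertex separators. For randomized and quantum algorithms, Aaronson \cite{Aar06} asked which parameters of a graph make the problem hard. Br\^anzei, Choo and Recker \cite{BCR24} took up this question, proved lower bounds in terms of congestion and separation number, and found the randomized complexity of constant degree expanders within a logarithmic factor. Tight bounds are also known for the hypercube and for most grids. On a general graph, however, the known upper and lower bounds are polynomially far apart. The question behind this line of work is:
\emph{Given an arbitrary graph, how many queries does local search on it require?}

We answer it up to polylogarithmic factors, for both randomized and quantum algorithms. Most known lower bounds hide the local minimum at the end of a random walk, called a staircase. Most known algorithms combine random sampling, descent, and queries to separators. We prove a min--max theorem between these two methods: on every graph, the hardest staircase matches the best recursive combination of the three algorithmic tools.

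The same theorem relates the two models of computation. Br\^anzei and Recker \cite{BR24q} asked whether classical and quantum bounds for local search translate into each other. We show that the quantum speedup is at most quadratic on every graph, and that a speedup by the power $3/2$ is always available.

\paragraph{Roadmap to the paper.}
Section~\ref{sec:model} has the definitions, Section~\ref{sec:results} the results, and Section~\ref{sec:related} the related work. Section~\ref{sec:lower} turns unpredictable walks into lower bounds. Section~\ref{sec:decomp} builds a decomposition of the graph, from which Section~\ref{sec:walk} extracts a walk and Section~\ref{sec:alg} an algorithm. Section~\ref{sec:final} combines them. Appendix~\ref{app:prior} states the two results that we import, and Appendix~\ref{app:flows} proves two lemmas about flows.

\section{Model}\label{sec:model}

Throughout, $G=(V,E)$ is a connected undirected graph with $V=\{1,\dots,n\}$, $n\ge2$, and maximum degree $\Delta$. The set of neighbours of $u$ is $N(u)$. An algorithm knows $G$, has oracle access to a function $f$ from $V$ to a finite ordered set, and must output a \emph{local minimum}: a vertex $v$ with $f(v)\le f(u)$ for all $u\in N(v)$.

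\paragraph{Query complexity.}
Let $\RR(G)$ and $\QQ(G)$ be the numbers of queries that randomized and quantum algorithms need in the worst case to succeed with probability $9/10$. A quantum query maps $|x,z\rangle$ to $|x,z\oplus f(x)\rangle$. The symbols $\widetilde O$, $\widetilde\Omega$, $\widetilde\Theta$ hide only absolute constants and fixed powers of $\log n$. In particular, they hide no dependence on $\Delta$.

\paragraph{Timed walks.}
A \emph{timed walk} of \emph{duration} $K$ is a finite list of \emph{visits} $(t_1,v_1),\dots,(t_m,v_m)$, where $0=t_1\le\dots\le t_m=K$ are real numbers and consecutive vertices are equal or adjacent. Thus the walker may cross many edges in an instant, and it may wait between two visits. Waiting is not a visit. The \emph{history at time $t$} is the list of visits with $t_i\le t$. A \emph{random timed walk} is a finitely supported distribution on timed walks of a common duration. It need not be Markovian.

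\begin{definition}[Unpredictability]\label{def:U}
Let $a\in\{1,2\}$. A random timed walk is \emph{$a$-unpredictable} if for every vertex $x$, all reals $t\ge0$ and $j>0$, and every history of positive probability,
\[
\Pr\bigl[\,x\text{ is visited at a time greater than }t+j \bigm| \text{history at time }t\,\bigr]\le j^{-a}.
\]
Let $\UU_a(G)$ be the supremum of the durations of $a$-unpredictable walks on $G$.
\end{definition}

A walker can wait at a vertex of degree $\Delta$ for time $\Delta^{1/a}$ and then step to a random neighbour. On the other hand, given any history at time $0$, some vertex is the last one with probability at least $1/n$. Hence
\begin{equation}\label{eq:trivial}
\Delta^{1/a}\le \UU_a(G)\le n^{1/a}.
\end{equation}

\paragraph{Conventions.}
Paths are simple and may consist of one vertex. A \emph{scale} is one of the numbers $1,2,4,\dots$. We let $L$ be the least power of two with $L\ge C_0\log_2 n$, where $C_0$ is a sufficiently large absolute constant. Constants hidden in expressions such as $O(L^7)$ do not depend on $C_0$, so they can be absorbed by an extra factor of $L$.

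\section{Our contributions}\label{sec:results}

\subsection{A characterization for all graphs}

\begin{theorem}\label{thm:main}
For every connected graph $G$,
\[
\RR(G)=\widetilde\Theta\bigl(\UU_1(G)\bigr)\qquad\text{and}\qquad \QQ(G)=\widetilde\Theta\bigl(\UU_2(G)\bigr).
\]
In each case the complexity is $\Omega(\UU_a(G)/\log^2 n)$ and $O(\UU_a(G)\log^{23}n)$.
\end{theorem}

The powers of the logarithm are not optimized, and the theorem does not distinguish between graphs whose complexity is itself polylogarithmic.

Definition~\ref{def:U} optimizes over all stochastic processes on $G$. Nevertheless, the optimum can be estimated efficiently.

\begin{theorem}\label{thm:compute}
There is a randomized algorithm that, given $G$, computes in expected polynomial time two numbers $\KK_1$ and $\KK_2$ with $\RR(G)=\widetilde\Theta(\KK_1)$ and $\QQ(G)=\widetilde\Theta(\KK_2)$.
\end{theorem}

\paragraph{High level approach.}
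An adversary argument shows that an unpredictable walk gives a hard staircase. The main work is the converse: a graph with no long unpredictable walk has a fast algorithm.

The following example shows what such an algorithm has to exploit when degrees are large. Take $N$ junction vertices of degree $d\le N$ and many disjoint constant degree expanders, each with $d^2$ vertices. All neighbours of a junction lie in the expanders, and each expander vertex is adjacent to at most one junction. The graph can have $\Theta(Nd^3)$ vertices, so sampling from all of it is wasteful. It is better to sample only junctions. To get from one junction to a lower one, find a lower neighbour and run a fresh warm start inside its expander. This takes $O(d)$ expected queries per junction and $O(\sqrt{Nd})$ in total. In a grid, by contrast, the hardness is spread over $\log n$ length scales, and an analysis that loses a constant factor at each scale loses a power of $n$.

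We therefore split $G$ recursively along well connected separators, called hubs, and choose between two treatments of each piece. Working from the bottom up, we pack flows into the hub of a region from all hard pieces inside it, including vertices of high degree. If a piece can send enough flow, it is \emph{absorbed}. The walker can then use it, its weight is added to that of the region with no loss, and the algorithm samples it together with the region. If a piece cannot send enough flow, then a small cut separates it from the hub, except for routes through vertices that we mark as expensive. The algorithm queries that cut, and sampling ensures that it meets few expensive vertices. Pieces that are easy relative to the current budget are solved by a recursive call with its own sample. Each call samples at a slightly higher rate than the natural one, which keeps the losses from compounding.

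\subsection{Quantum versus randomized local search}

\begin{theorem}\label{thm:speedup}
For every connected graph $G$,
\[
\QQ(G)=\widetilde O\bigl(\RR(G)^{2/3}\bigr)\qquad\text{and}\qquad \RR(G)=\widetilde O\bigl(\QQ(G)^2\bigr).
\]
\end{theorem}

The first exponent is attained by the hypercube \cite{Zha09} and the second by the star \cite{Aar06}. For comparison, the bounds of Santha and Szegedy \cite{SS04} give $\RR(G)=\widetilde O(\QQ(G)^{10})$. We know of no earlier result guaranteeing a polynomial quantum speedup over randomized algorithms on every graph.

\subsection{Corollaries for unique minima and for expanders of any degree}

\begin{corollary}\label{cor:unique}
On every graph, the promise that $f$ has a unique local minimum lowers the randomized and quantum query complexities by at most a polylogarithmic factor.
\end{corollary}

The next corollary illustrates how Definition~\ref{def:U} is applied to a concrete family.

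\begin{corollary}\label{cor:expander}
Fix $\varepsilon>0$. Let $G$ be $d$-regular, with $d$ arbitrary, and suppose that all adjacency eigenvalues but the largest are at most $(1-\varepsilon)d$ in absolute value. Then $\RR(G)=\widetilde\Theta(\sqrt{nd})$ and $\QQ(G)=\widetilde\Theta(n^{1/3}d^{1/6})$, with constants depending on $\varepsilon$.
\end{corollary}

\section{Related work}\label{sec:related}

Aldous \cite{Ald83} analyzed steepest descent from the best of a random sample, which uses $O(\sqrt{n\Delta})$ queries, and proved a nearly matching lower bound on the hypercube. Aaronson \cite{Aar06} gave the quantum upper bound $O(n^{1/3}\Delta^{1/6})$ and introduced the relational adversary method, a classical analogue of the method of Ambainis \cite{Amb02}. Zhang \cite{Zha09} found the exact order of both complexities on the hypercube and on grids of large enough dimension. Sun and Yao \cite{SY09} obtained nearly tight quantum bounds in dimensions two and three. Dinh and Russell \cite{DR10} treated vertex transitive graphs, and Verhoeven \cite{Ver06} gave upper bounds in terms of the genus.

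For graphs of separation number $s$, Santha and Szegedy \cite{SS04} proved a deterministic upper bound of $O((s+\Delta)\log n)$ and a quantum lower bound of $\Omega((s/\Delta)^{1/8}/\log n)$. Br\^anzei, Choo and Recker \cite{BCR24} proved the randomized lower bounds $\Omega((s/\Delta)^{1/4})$ and $\Omega(n^{3/2}/g)$, where $g$ is the vertex congestion. Br\^anzei and Recker added a bound in terms of mixing times \cite{BR24s} and the quantum bound $\Omega(n^{3/4}/\sqrt g)$ \cite{BR24q}. The quantum bound $\Theta(n^{1/3})$ for random regular graphs of fixed degree, and for certain expanders of large girth, is reported in \cite{Sen26}. Algorithms with few rounds on general graphs are studied in \cite{BPP26}.

\subsection{Comparison with prior works}

Staircases, a bit hidden at the minimum, and pairs of walks with a common prefix are standard in lower bounds for local search \cite{Aar06,BCR24}. Weights that depend on the time since two walks diverged appear in \cite{Zha09}, and steps of many different lengths in \cite{SY09}.

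Definition~\ref{def:U} is a variant of the predictability profile of Benjamini, Pemantle and Peres \cite{BPP98}, who built unpredictable walks on the integers from tree-indexed processes. Our walk is also indexed by a tree of time intervals. Bubeck and Mikulincer \cite{BM20} used the walks of \cite{BPP98} to prove a lower bound for finding stationary points in the plane. They also gave algorithms that alternate cutting and descent.

Our hubs form the vertex expander hierarchy of Long, Pettie and Saranurak \cite{LPS25}. Routing along a hierarchy of well connected sets goes back to R\"acke \cite{Rac02}, and our packing lemma uses ball growing in the manner of Leighton and Rao \cite{LR99}. The new ingredients are the absorption process on this hierarchy and the walk and algorithm derived from it.

\section{Lower bounds for local search via unpredictable walks}\label{sec:lower}

\begin{theorem}\label{thm:lower}
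We have $\RR(G)=\Omega(\UU_1(G)/L^2)$ and $\QQ(G)=\Omega(\UU_2(G)/L^{3/2})$. Both bounds hold under the promise that the local minimum is unique.
\end{theorem}

\subsection{Basic definitions}

Let $Y$ be an $a$-unpredictable walk of duration $K$, so $K\le n$ by \eqref{eq:trivial}. By prepending a fixed path to each possible first vertex at time $0$, we may assume that $Y$ starts at vertex $1$.

For an outcome $y$, put $f_y(x)=-i$ if the last visit to $x$ is the $i$-th visit of $y$. If $x$ is never visited, let $f_y(x)$ be the distance from $x$ to vertex $1$. An unvisited vertex has a lower neighbour on a shortest path to $1$. A visited vertex other than the final one has a lower neighbour right after its last visit. So the final vertex is the unique local minimum.

For $b\in\{0,1\}$, let $g_{y,b}(x)=(f_y(x),b)$ if $x$ is the final vertex and $g_{y,b}(x)=(f_y(x),\bot)$ otherwise. A local search algorithm yields an algorithm that computes $b$ from $g_{y,b}$, with a constant factor more queries. We bound the number of queries of the latter.

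In this section $t$ ranges over the $k=\lceil K\rceil$ integers in $[0,K)$. Let $\E_t$ denote expectation over two copies $Y,Y'$ of the walk that share their history at time $t$ and are independent given it. Let $\tau_x(y)$ be the time of the last visit of $y$ to $x$, or $-\infty$ if there is none. Final vertices are visited at time $K>t$, so for such a pair
\begin{equation}\label{eq:differ}
g_{Y,0}(x)\ne g_{Y',1}(x)\quad\Longrightarrow\quad \tau_x(Y)>t\ \text{ or }\ \tau_x(Y')>t.
\end{equation}
Put $\Lambda_1=(0,2]$, and $\Lambda_j=(j,2j]$ for the scales $2\le j\le n$. These at most $L$ intervals cover $(0,K]$. Define
\[
p_t^{x,j}(y)=\Pr\bigl[\tau_x(Y)-t\in\Lambda_j \bigm| Y\text{ and }y\text{ have the same history at time }t\bigr].
\]
Call $y$ \emph{good} if $\sum_t p_t^{x,j}(y)\le Lj^{1-a}$ for all $x$ and $j$. Let $\chi$ be the indicator that both $Y$ and $Y'$ are good.

\subsection{Proof of the lower bound}

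\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemma~\ref{lem:good} below, $\sum_t\E_t[\chi]\ge0.98k$.

\emph{Randomized algorithms ($a=1$).} Run the algorithm on $g_{Y,0}$ and $g_{Y',1}$ with the same coins. Averaging also over the coins, let
\[
\Phi_m=\sum_t\E_t\bigl[\chi\cdot\one\{\text{the first $m$ answers agree in the two runs}\}\bigr].
\]
Then $\Phi_0\ge0.98k$. The final value is at most $0.2k$, since one of two identical runs gives the wrong bit.

Fix the coins, and let $x(y,b)$ be query number $m+1$ on input $g_{y,b}$. If the runs first disagree at this query, then $x(Y,0)=x(Y',1)$. By \eqref{eq:differ}, either $\tau_{x(Y,0)}(Y')>t$ or $\tau_{x(Y',1)}(Y)>t$. The first event has total weight at most
\[
\E\Bigl[\one\{Y\text{ is good}\}\sum_j\sum_t p_t^{x(Y,0),j}(Y)\Bigr]\le L^2,
\]
and the second is symmetric. Thus $\Phi_m-\Phi_{m+1}\le2L^2$, and $\Omega(K/L^2)$ queries are needed.

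\emph{Quantum algorithms ($a=2$).} Let $\psi^m_{y,b}$ be the state after $m$ queries to $g_{y,b}$, and put
\[
\Phi_m=\sum_t\E_t\bigl[\chi\cdot|\langle\psi^m_{Y,0},\psi^m_{Y',1}\rangle|\bigr].
\]
Again $\Phi_0\ge0.98k$. The final value is at most $2\sqrt{0.1\cdot0.9}\,k=0.6k$. Just before a query, let $\alpha_{y,b,x}$ be the norm of the part of the state that queries $x$, so that $\sum_x\alpha_{y,b,x}^2=1$. The query changes an inner product by at most $2\sum_x\alpha_{Y,0,x}\alpha_{Y',1,x}$, summed over the $x$ where the two inputs differ.

Fix $j$, and write $\xi=\chi\cdot\one\{\tau_x(Y')-t\in\Lambda_j\}$. Conditioning on $Y$ and using goodness gives the first bound below. The second holds because, for fixed $Y'$ and $x$, at most $2j$ values of $t$ have $\xi\neq0$:
\[
\sum_{t,x}\E_t\bigl[\xi\,\alpha_{Y,0,x}^2\bigr]\le \frac Lj,
\qquad
\sum_{t,x}\E_t\bigl[\xi\,\alpha_{Y',1,x}^2\bigr]\le 2j.
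\]
By Cauchy--Schwarz, $\sum_{t,x}\E_t[\xi\,\alpha_{Y,0,x}\alpha_{Y',1,x}]\le\sqrt{2L}$. Summing over $j$ and over the two symmetric cases in \eqref{eq:differ} shows that a query changes $\Phi_m$ by $O(L^{3/2})$.
\end{proof}

\subsection{Helper lemma}

\begin{lemma}\label{lem:good}
The walk $Y$ is good with probability at least $0.99$.
\end{lemma}

\begin{proof}
We use the moment argument of Khas'minskii \cite{Kha59}. Fix $x$ and $j$, and write $p_t=p_t^{x,j}(Y)$ and $\eta=2j^{1-a}$. Given the history at time $t$, the expectation of $\sum_{t'\ge t}p_{t'}$ is the expected number of $t'\ge t$ with $\tau_x(Y)-t'\in\Lambda_j$. This number is at most $2j$, and for $j\ge2$ it vanishes unless $\tau_x(Y)>t+j$. So the conditional expectation is at most $\eta$.

Each $p_t$ is determined by the history at time $t$. Summing out the largest index repeatedly gives
\[
\E\Bigl[\Bigl(\sum_tp_t\Bigr)^r\Bigr]\le r!\;\E\sum_{t_1\le\dots\le t_r}p_{t_1}\cdots p_{t_r}\le r!\,\eta^r.
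\]
Hence $\E\exp(\sum_tp_t/(2\eta))\le2$, and $\Pr[\sum_tp_t>Lj^{1-a}]\le2e^{-L/4}$. Take a union bound over $x$ and $j$.
\end{proof}

\section{A decomposition of the graph}\label{sec:decomp}

Fix $a\in\{1,2\}$. This section defines the number $\KK_a$.

\subsection{Basic definitions}

We use two lemmas about flows, both proved in Appendix~\ref{app:flows}.

\begin{lemma}[Hubs]\label{lem:hub}
Every nonempty connected set $H\subseteq V$ has a nonempty subset $T_H$, its \emph{hub}, with the following properties. Each component of $G[H\setminus T_H]$ has at most $|H|/2$ vertices. For $y,z\in T_H$ there are random $y$--$z$ paths $P^{y,z}$ in $G[H]$ such that
\[
\frac1{|T_H|}\sum_{y,z\in T_H}\Pr[x\in P^{y,z}]\le L\qquad\text{for every vertex }x.
\]
The hub can be found in expected polynomial time.
\end{lemma}

\begin{lemma}[Packing or cutting]\label{lem:pack}
Let $G'$ be an induced subgraph of $G$, let $T\subseteq V(G')$, and let $k\ge1$ be an integer. Consider finitely many \emph{sources} $i$, each with a set $X_i\subseteq V(G')$ and a capacity $\gamma_i>0$. In polynomial time one can find loads $\ell_i\in[0,\gamma_i]$, a random $X_i$--$T$ path $\pi_i$ in $G'$ for each source of positive load, and a set $C\subseteq V(G')$, such that:
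\begin{enumerate}[(i)]
\item for every vertex $x$, we have $\Pr[x\in\pi_i]\le1/k$ for each such $i$, and $\sum_i\ell_i\Pr[x\in\pi_i]\le1$;
\item $|C|\le\frac L2\sum_i\ell_i$, and $G'$ contains $|C|$ vertex disjoint $C$--$T$ paths;
\item if $\ell_i<\gamma_i$, then some set of fewer than $k$ vertices meets every $X_i$--$T$ path in $G'-C$.
\end{enumerate}
\end{lemma}

A source with $\ell_i=\gamma_i$ is \emph{saturated}.

\begin{definition}[Regions]
The set $V$ is a \emph{region}, and if $H$ is a region then so is each component of $G[H\setminus T_H]$. For a nonempty connected set $U$, let $\reg(U)$ be the smallest region containing $U$.
\end{definition}

Any two regions are nested or disjoint, each vertex lies in at most $L$ regions, and the hubs partition $V$. A connected set $U$ always meets the hub of $\reg(U)$.

We now process the regions in increasing order of size. Each region $B$ receives sets $S^B_1\supseteq S^B_2\supseteq S^B_4\supseteq\cdots$, some tokens, a family of regions $F(B)$, and a scale $h(B)$ that measures its hardness.

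\begin{definition}[The sets $S^B_s$]\label{def:S}
Put $S^B_s=\emptyset$ for scales $s>n$. For the scales $2\le s\le n$, in decreasing order, apply Lemma~\ref{lem:pack} with
\[
G'=G[B\setminus S^B_{2s}],\qquad T=T_B\setminus S^B_{2s},\qquad k=s^a,
\]
and the following sources:
\begin{itemize}
\item each vertex $u$ of $G'$, with set $N(u)\cap V(G')$ and capacity $1$;
\item each region $H\subsetneq B$ with $h(H)\ge4s$, with set $T_H\cap V(G')$ and capacity $h(H)^a/L^5$.
\end{itemize}
Let $S^B_s$ be the union of $S^B_{2s}$, the set $C$, and the saturated vertex sources. Finally, put $S^B_1=S^B_2\cup T_B$. We say that $B$ \emph{absorbs} $H$ if $H$ is saturated at some scale.
\end{definition}

Sources belonging to different regions or different scales are regarded as distinct. For $s\ge2$, let $\lambda^B_s$ be the total load of the sources of $B$ at scales $s$ and above.

\begin{definition}[Tokens, mass, and $\KK_a$]\label{def:mass}
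The region $B$ owns one \emph{token} of scale $1$ for each vertex of $T_B$, and $\lfloor\lambda^B_s/s^a\rfloor$ tokens of scale $s$ for each $s\ge2$. A token of scale $s$ has \emph{mass} $s^{a+1}$. Put
\[
F(B)=\{B\}\cup\bigcup_{H\text{ absorbed by }B}F(H).
\]
Let $M(B)$ be the total mass of the tokens owned by the regions in $F(B)$. Let $h(B)$ be the scale with
\[
h(B)^{a+1}\le M(B)<(2h(B))^{a+1}.
\]
Finally, $\KK_a$ is the maximum of $\Delta^{1/a}$ and of $h(B)$ over all regions $B$.
\end{definition}

Note that $H\in F(B)$ implies $F(H)\subseteq F(B)$. The total load at one scale is at most $n$, so $M(B)\le3n^4$ and $h(B)\le2n^2$. In particular, at most $L$ scales are ever involved.

\subsection{Helper lemmas}

\begin{lemma}\label{lem:size}
For every region $B$ and scale $s\le h(B)$, we have $s|S^B_s|\le9L\,M(B)$.
\end{lemma}

\begin{proof}
Let $2\le s\le2h(B)$. Lemma~\ref{lem:pack}(ii) gives $|S^B_s|\le L\lambda^B_s$, since each saturated vertex has load $1$. Also, $s\lambda^B_s$ is at most the mass of the scale $s$ tokens of $B$ plus $s^{a+1}$, and hence at most $9M(B)$. For $s=1$, use $|S^B_1|\le|T_B|+|S^B_2|$ and $|T_B|\le M(B)$.
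\end{proof}

\begin{lemma}\label{lem:cut}
Let $B$ be a region and $s\ge2$ a scale.
\begin{enumerate}[(i)]
\item For each $u\in B\setminus S^B_s$ there is a set $P^B_s(u)$ of at most $Ls^a$ vertices, not containing $u$, that meets every path from $u$ to $S^B_1\setminus\{u\}$ in $G[B\setminus S^B_s]$.
\item For each region $H\subsetneq B$ with $h(H)\ge4s$ and $H\notin F(B)$, there is a set $P^B_s(H)$ of at most $Ls^a$ vertices that meets every path from $T_H$ to $S^B_1$ in $G[B\setminus S^B_s]$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $s>n$, take $B\setminus\{u\}$ and $B$. Otherwise $u$ or $H$ is an unsaturated source at scale $s$. Let $X$ be its set and $G_s=G[B\setminus S^B_s]$. By Lemma~\ref{lem:pack}(iii), a set $P_0$ of fewer than $s^a$ vertices meets all $X$--$T_B$ paths in $G_s$. Let $D$ be the set of vertices reachable from $X$ in $G_s-P_0$. Then $D\cap T_B=\emptyset$, and every path in $G_s$ from $D\cup P_0$ to $T_B$ meets $P_0$.

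Consider a scale $2\le s'<s$. The graph used at that scale is a subgraph of $G_s$. By the disjoint paths of Lemma~\ref{lem:pack}(ii), its set $C$ has at most $|P_0|$ vertices in $D$. A vertex of $D$ saturated at scale $s'$ sends load $1$ along paths that start in $D\cup P_0$. By Lemma~\ref{lem:pack}(i), there are at most $|P_0|$ such vertices. Hence $|D\cap S^B_1|\le2|P_0|\log_2n$.

The set $P_0\cup(D\cap S^B_1)$ has at most $Ls^a$ vertices and meets every $X$--$S^B_1$ path in $G_s$. This proves (ii). For (i), remove $u$ from this set, and note that a path from $u$ continues as a path from $X$ that avoids $u$.
\end{proof}

\section{Unpredictable walks via the decomposition}\label{sec:walk}

\begin{theorem}\label{thm:walk}
We have $\UU_a(G)\ge\KK_a/L^{11}$.
\end{theorem}

\subsection{Basic definitions}

A \emph{relaxed walk} is a timed walk that may also make \emph{jumps}. A jump is a pair of consecutive visits, made at the same time, to any two vertices of one hub. For each region $A$, in increasing order of size, we define a random relaxed walk $\Gamma_A$. It stays in $A$, has duration $h(A)$, and begins and ends in $T_A$.

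\paragraph{The tree.}
For each $H\in F(A)\setminus\{A\}$, choose as its parent one region $B\in F(A)$ that absorbs it. Let $\pi_H$ be the random $T_H$--$T_B$ path of a corresponding saturated source. Attach each token of a region in $F(A)$ to its owner. This gives a tree rooted at $A$ whose leaves are tokens. All regions in the subtree of $H$ belong to $F(H)$.

Lay out the tokens on $[0,M(A))$ in depth-first order, giving each a half-open interval whose length is its mass. The tokens in the subtree of a node $z$ fill an interval $I_z$. Put $\sigma_z=s$ if $z$ is a token of scale $s$, and $\sigma_z=2h(H)$ if $z$ is a region $H$. Then $|I_z|\le\sigma_z^{a+1}$.

For a scale $d$, a \emph{block of span $d$} is an interval $[rd^{a+1},(r+1)d^{a+1})\subseteq[0,M(A))$ with $r$ an integer. For a block $I$, let $z(I)$ be the deepest node with $I\subseteq I_{z(I)}$. If $I$ has span $1$, then $z(I)$ is a token.

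\paragraph{Excursions.}
Every traversal of a random path below uses a fresh sample and takes no time. An \emph{excursion} of a token of scale $1$ visits the corresponding hub vertex, waits for time $1$, and visits it again. A token of $B$ of scale $s\ge2$ has an excursion of duration $d$ for each scale $d\le s$:
\begin{enumerate}
\item Choose a source $i$ of $B$ at scale $s$ or above, with probability $\ell_i/\lambda^B_s$. Traverse $\pi_i$ backwards.
\item If the source is a vertex, visit it and wait for time $d$. If it is a region $H$, run an independent copy of $\Gamma_H$ with all times multiplied by $d/h(H)$. This factor is at most $1/4$.
\item Traverse $\pi_i$ forwards.
\end{enumerate}

\paragraph{The walk.}
The walk $\Gamma_A$ is generated by $\Run([0,h(A)^{a+1}))$. A call $\Run(I)$ on a block of span $d$ takes time $d$. It \emph{opens} the nodes on the tree path from $z_0$ down to $z(I)$, excluding $z_0$. Here $z_0=A$ for the first call, and otherwise $z_0=z(I_0)$ for the block $I_0$ of the caller. The call proceeds as follows:
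\begin{enumerate}
\item For each opened region $H$, from top to bottom, traverse $\pi_H$ backwards.
\item If $z(I)$ is a token, make its excursion of duration $d$. Otherwise do the following twice, independently: choose one of the $2^{a+1}$ blocks of span $d/2$ in $I$ uniformly, and call $\Run$ on it.
\item For each opened region $H$, from bottom to top, traverse $\pi_H$ forwards.
\end{enumerate}
Consecutive pieces are joined by an edge at a vertex source or by a jump, so the result is a relaxed walk.

\subsection{Proof of the bound on the duration}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
By \eqref{eq:trivial}, it suffices to show $\UU_a(G)\ge h(A)/L^{11}$ for every region $A$. Replace each jump of $\Gamma_A$, say from $y$ to $y'$ in $T_H$, by $P^{y,z}$ followed by the reverse of $P^{y',z}$. Here $z\in T_H$ is uniform, all choices are fresh, and the new visits occur at the time of the jump. This gives a random timed walk.

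The replacement visits $x$ at most $\rho_y(x)+\rho_{y'}(x)$ times in expectation, where $\rho_y(x)=|T_H|^{-1}\sum_z\Pr[x\in P^{y,z}]$. As $x$ lies in at most $L$ regions, Lemma~\ref{lem:hub} gives $\sum_{y\in V}\rho_y(x)\le L^2$. Each visit of $\Gamma_A$ belongs to at most two jumps, and these occur at the time of the visit.

Condition on the history of $\Gamma_A$ at time $t$ and on the replacements made up to then. By Lemma~\ref{lem:relaxed} below, the expected number of visits to $x$ after time $t+j$ is at most $(1+2L^2)L^8j^{-a}\le L^{11}j^{-a}$. Dividing all times by $L^{11}$ gives an $a$-unpredictable walk.
\end{proof}

\subsection{Helper lemmas}

\begin{lemma}\label{lem:open}
A call of span $d$ on any fixed block, together with the calls below it, opens a node $z$ at most $32(\sigma_z/d)^a$ times in expectation.
\end{lemma}

\begin{proof}
If the call itself opens $z$, then $\sigma_z\ge d$ and no call below it opens $z$. Otherwise, a call below it opens $z$ only if its block is a maximal block contained in $I_z$. There are at most $2\cdot2^{a+1}\le16$ such blocks of each span $d'$, and none with $d'>\sigma_z$. A given block of span $d'$ is chosen at most $(d/d')(d'/d)^{a+1}=(d'/d)^a$ times in expectation. Sum over $d'$.
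\end{proof}

\begin{lemma}\label{lem:relaxed}
For every region $A$ and vertex $x$:
\begin{enumerate}[(i)]
\item the expected number of visits of $\Gamma_A$ to $x$ is at most $L^8h(A)^{-a}$;
\item given any history at a time $t\ge0$, and for any $j>0$, the expected number of visits to $x$ after time $t+j$ is at most $L^8j^{-a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|A|$ and start with (ii). Condition on all choices of blocks, sources and paths made by time $t$, and on the histories so far of the copies of the walks $\Gamma_H$. This determines the history of $\Gamma_A$.

A call is \emph{running} if it started by time $t$ and ends after time $t$. It is \emph{pending} if it has not started but its caller is running. There is at most one pending call of each span $d$. It ends by time $t+2d$, so it matters only if $d>j/2$. By Lemma~\ref{lem:open}, the pending calls that matter and the calls below them open $z$
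\begin{equation}\label{eq:openings}
O\bigl((\sigma_z/j)^a\bigr)
\end{equation}
times in expectation. A running call matters only if its span exceeds $j$. At most one such call has opened $z$, and in that case $\sigma_z>j$. So \eqref{eq:openings} covers these calls too.

We bound four kinds of visits to $x$. At most $L^2$ applications of Lemma~\ref{lem:pack} involve $x$, one for each scale and each region containing $x$.

\emph{The paths $\pi_H$.} Each opening of $H$ causes two traversals, and the load of the source is $h(H)^a/L^5$. By \eqref{eq:openings} and Lemma~\ref{lem:pack}(i), these paths contribute
\[
O(j^{-a})\sum_Hh(H)^a\Pr[x\in\pi_H]=O(L^7j^{-a}).
\]

\emph{New excursions, apart from copies of $\Gamma_H$.} The region $B$ has at most $\lambda^B_s/s^a$ tokens of scale $s\geq 2$, and each is opened $O((s/j)^a)$ times in expectation. Summing over $s$, a given source $i$ is chosen $O(L\ell_ij^{-a})$ times. The paths $\pi_i$ therefore contribute $O(L^3j^{-a})$. The same bound holds for visits to $x$ as a vertex source, whose load is at most $1$, and as the vertex of a token of scale $1$.

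\emph{New copies of $\Gamma_H$.} At most $L^3$ sources are regions $H$ containing $x$. Each has load at most $h(H)^a/L^5$. By (i) for $H$, they contribute at most
\[
L^3\cdot O\bigl(L\cdot h(H)^aL^{-5}j^{-a}\bigr)\cdot L^8h(H)^{-a}=O(L^7j^{-a}).
\]

\emph{The excursion in progress.} It matters only if its duration $d$ exceeds $j$. Its source has scale at least $d$, so its return path contains $x$ with probability at most $d^{-a}\le j^{-a}$. For a token of scale $1$ there is one remaining visit, and $1\le j^{-a}$. If a copy of $\Gamma_H$ is in progress, then a delay of $j$ corresponds to a delay of at least $4j$ in that copy. By (ii) for $H$, it contributes at most $L^8(4j)^{-a}$.

The total is at most $(O(L^7)+L^8/4)j^{-a}\le L^8j^{-a}$, which proves (ii). For (i), apply Lemma~\ref{lem:open} to the first call. This gives \eqref{eq:openings} with $j=h(A)$, and the first three estimates then account for all visits.
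\end{proof}

\section{Upper bounds for local search via nested warm starts}\label{sec:alg}

We analyze one algorithm in four settings. The parameter $a$ selects the decomposition, and $q$ selects the model: $q=1$ is randomized and $q=2$ is quantum. Let
\[
(a,q,\beta)\in\bigl\{(1,1,1),\ (2,2,1),\ (1,2,\tfrac23),\ (2,1,2)\bigr\}.
\]
In each setting,
\begin{equation}\label{eq:exponents}
\tfrac23\le\beta\le2,\qquad a\le q\beta,\qquad a+1-\min\{1,\beta\}\le q\beta.
\end{equation}

\begin{theorem}\label{thm:upper}
In each of the four settings, local search on $G$ can be solved with $O(L^{12}\KK_a^\beta)$ queries.
\end{theorem}

\subsection{Basic definitions}

Break ties in $f$ by vertex number. The algorithm keeps a \emph{current vertex} $v$ and a set of \emph{dead} vertices, which is initially empty. The other vertices are \emph{live}. This state is shared by all procedures.

The only access to $f$ is through \emph{probes}. To probe a set $P$, find the minimum of $f$ on $P\cup\{v\}$, make it the current vertex, and declare the rest of this set dead. We assign the probe the \emph{cost} $(|P|+1)^{1/q}$. Every dead vertex has a larger value than $v$, so it never becomes current again. To \emph{refresh} a set $U\ni v$ means to replace it by the component of $v$ among the live vertices of $U$.

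\paragraph{The procedure $\Clear(A,W)$.}
Here $A$ is a region and $v\in W\subseteq A$. The aim is to separate $v$ from the rest of $T_A$ by dead vertices, within $W$. The \emph{price} $c(x)$ of a vertex is the largest scale $s$ such that $x\in S^B_s$ for some $B\in F(A)$ with $h(B)\ge s$. It is $0$ if there is no such scale.
\begin{enumerate}
\item Put $J=h(A)/L^6$. If $J<2$, probe $T_A\cap W$ and return.
\item Probe a random set that contains each $x\in W$ independently with probability
\[
p_x=\min\{1,(c(x)/J)^\beta\}.
\]
\item If $c(v)\ge J$, return; such a call is \emph{stuck}. Otherwise run $\Trap(A,J,W)$ and return.
\end{enumerate}

\paragraph{The procedure $\Trap(B,J,W)$.}
A call of $\Trap$ \emph{belongs} to the innermost call $\Clear(A,\cdot)$ enclosing it, and uses the prices of that call. Its arguments satisfy $B\in F(A)$, $v\in W\subseteq B$, and $c(v)<J$, where $J$ is a scale with $2\le J\le h(B)$.

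The procedure works in \emph{passes}. A pass maintains a connected set $U$ of live vertices with $v\in U\subseteq W$. We use three terms relative to $U$.
\begin{itemize}
\item An \emph{exit} is a live vertex of $W\setminus U$ adjacent to $U$.
\item To probe $P$ \emph{locally} is to probe those vertices of $P$ that lie in $U$ or are exits.
\item A region $B'\in F(A)$ is \emph{active} if $U\subseteq B'$ and $U\cap S^{B'}_1\subseteq\{v\}$.
\end{itemize}

A pass starts with $U$ equal to the component of $v$ among the live vertices of $(W\setminus S^B_1)\cup\{v\}$, and with the \emph{budget} $j=\max\{2,2c(v)\}$. It performs rounds until the budget is \emph{finished}. Then, if $j<J$, it doubles $j$ and continues. If $j=J$, the pass is \emph{complete} and $\Trap$ returns $U$.

A \emph{round} consists of two actions. Let $H=\reg(U)$ at the start of the round.
\begin{description}
\item[First action.] Follow the first case that applies.
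\begin{enumerate}[(a)]
\item If $U\cap T_H\subseteq\{v\}$, do nothing.
\item If $h(H)<4j$, run $\Clear(H,U)$.
\item If $H\in F(A)$, run $\Trap(H,j,U)$, and replace $U$ by the set it returns, if any.
\item Otherwise, probe locally the union of the sets $P^{B'}_j(H)$ over the active $B'$ with $h(B')\ge j$.
\end{enumerate}
\item[Second action.] Probe locally the union of the sets $P^{B'}_j(v)$ over the active $B'$ with $h(B')\ge j$, and of the sets $S^{B'}_{j/2}$ over the active $B'$ with $h(B')=j/2$.
\end{description}
After each action we test whether $v\notin U$ or $c(v)\ge j$. If so, the pass is \emph{interrupted}. Then $\Trap$ starts a new pass if $c(v)<J$, and otherwise quits without returning a set. If the pass is not interrupted, we refresh $U$.

An uninterrupted round finishes the budget in two situations: the second action left $v$ unchanged, or case (d) applied and $U$ still meets $T_H$ at the end of the round.

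\paragraph{Immediate properties.}
Both procedures probe only inside their set $W$. During a pass, $U$ shrinks and former current vertices die, so an active region stays active. In particular, $B$ is active throughout. Since $T_B\subseteq S^B_1$, we have $H\subsetneq B$ in cases (b)--(d), so the recursion is well founded.

Until an interruption we have $c(v)<j$. It follows that
\begin{equation}\label{eq:active}
U\subseteq B'\setminus S^{B'}_j\qquad\text{for every active $B'$ with }h(B')\ge j.
\end{equation}
Thus Lemma~\ref{lem:cut}(i) provides the sets in the second action. In case (d) we have $h(H)\ge4j$, and $H\notin F(A)\supseteq F(B')$ for every active $B'$, so Lemma~\ref{lem:cut}(ii) applies. Finally, a pass cannot be interrupted while its starting vertex is current. Hence each call has at most $n$ passes.

\subsection{Proof of the upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
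Start with $U=V$ and any current vertex. Repeat the following: run $\Clear(\reg(U),U)$ and probe $N(v)$. If this probe leaves $v$ unchanged, output $v$, which is a local minimum. Otherwise refresh $U$. The set $U$ is always a component of the live vertices when an iteration starts, so $v$ stays in it.

By Lemma~\ref{lem:correct}(iii) below, $\reg(U)$ shrinks at least once in any two consecutive iterations. So there are at most $2L$ iterations. By Lemma~\ref{lem:cost} and $\Delta^{1/q}\le\KK_a^\beta$, the expected total cost is $O(L^{11}\KK_a^\beta)$. Stop the algorithm before its cost exceeds twenty times this bound. This causes failure with probability at most $1/20$.

For $q=1$, the cost of a probe is its number of queries. For $q=2$, implement probes by Theorem~\ref{thm:dh}. There are $2^{O(L)}$ probes, so a factor $O(L)$ in the number of queries makes all of them correct with probability $19/20$.
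\end{proof}

\subsection{Helper lemmas}

\begin{lemma}\label{lem:correct}
The procedures have the following properties.
\begin{enumerate}[(i)]
\item A pass performs at most $2L$ rounds with any given budget.
\item When budget $j$ is finished, every exit lies in $S^{B'}_j$ for some active $B'$ with $h(B')\ge j$. In particular, every exit has price at least $j$.
\item If $\Clear(A,W)$ is not stuck, then on return the component of $v$ among the live vertices of $W$ meets $T_A$ in no vertex other than $v$. If it is stuck, then once $v$ has died, no call $\Clear(A,W')$ with $W'\subseteq W$ is stuck.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction, we may assume the lemma for all calls made by the call under consideration.

(i) Consider an uninterrupted round that does not finish the budget. Its second action kills the vertex that was current before that action. We claim that $U$ ends up disjoint from $T_H$, unless a stuck call was made in case (b). This is clear in case (a) and follows from (iii) in case (b). In case (c), the region $H$ is active for the returned set. In case (d), the budget would otherwise be finished. By (iii), two consecutive rounds cannot make stuck calls on the same region. Hence $\reg(U)$ shrinks at least once in every two rounds.

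(ii) Call an active region $B'$ a \emph{witness} for an exit $x$ if either
\[
h(B')\ge j\ \text{ and }\ x\in S^{B'}_1,\qquad\text{or}\qquad h(B')=j/2\ \text{ and }\ x\in S^{B'}_{j/2}.
\]
Every exit has a witness throughout budget $j$. At the start of a pass, $B$ is a witness. At the start of a later budget, use (ii) for the preceding budget. Probes and calls of $\Clear$ create no new exits. A new exit created in case (c) is an exit of the inner call, whose last budget is $j$, so it has a witness by (ii) for that call.

Now let $x$ be an exit when the budget is finished. Suppose first that the second action left $v$ unchanged. Let $B'$ be a witness for $x$ just before that action. If $h(B')=j/2$, then $x$ was probed and is dead, which is impossible. So $h(B')\ge j$. If $x\notin S^{B'}_j$, then by \eqref{eq:active} there is a path from $v$ through $U$ to $x$ in $G[B'\setminus S^{B'}_j]$, and all its vertices are live. By Lemma~\ref{lem:cut}(i), it contains a vertex other than $v$ that was just probed. This is a contradiction.

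Otherwise case (d) applied, $U$ still meets $T_H$, and the second action changed $v$. Then all vertices probed in the first action are dead. Let $B'$ be a witness for $x$ at the start of the round. As before, $h(B')\ge j$. If $x\notin S^{B'}_j$, then a live path from $T_H$ through $U$ to $x$ contradicts Lemma~\ref{lem:cut}(ii).

(iii) This is clear if the call returns in Step 1. Step 2 probes every vertex of $W$ of price at least $J$, so afterwards none of them is live except possibly $v$. This proves the second statement. If the call is not stuck, all these vertices are dead. Then $\Trap(A,J,W)$ returns a set $U$, which has no exits by (ii). So $U$ is the component in question, and $U\cap T_A\subseteq\{v\}$ because $A$ is active.
\end{proof}

The next lemma charges the work to vertices that the algorithm passes on its way down.

\begin{lemma}\label{lem:rounds}
Fix a call $\Clear(A,W)$ that runs $\Trap$. Let $Z$ be the set of vertices of $W$ whose value is at most that of the current vertex after Step 2. In the calls of $\Trap$ belonging to this call, the total number of rounds with budget $j$ is at most
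\[
2L^2\Bigl(1+2L\,\bigl|\{x\in Z: c(x)\ge j/2\}\bigr|\Bigr).
\]
\end{lemma}

\begin{proof}
We consider only passes of these calls. At most $L$ of them are in progress at any moment, since their regions are strictly nested.

\emph{Interrupted passes.} Suppose a pass is interrupted with budget $j'$. We claim that its starting vertex or the current vertex has price at least $j'/2$. This is clear if $c(v)\ge j'$. Otherwise $v$ was an exit. If $j'$ is not the first budget of the pass, then all exits have price at least $j'/2$, by Lemma~\ref{lem:correct}(ii) for the preceding budget and for the inner calls. If $j'$ is the first budget, then either $j'=2$ and all exits have price at least $1$, or the starting vertex has price $j'/2$.

Charge the pass to such a vertex $x$, which lies in $Z$. The current vertex changes during every interrupted pass. So a pass charged to $x$ was in progress when $x$ became current or when $x$ died. Each vertex is therefore charged at most $2L$ times.

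\emph{Complete passes.} Attach each complete pass of a call made in case (c) to the pass that made the call. This partitions the passes into families. Each family is headed by an interrupted pass or by the last pass of the outermost call. No budget in a family exceeds the last budget of its head.

List in chronological order the sets $U$ held by the members of one family, following the innermost member in progress. These sets decrease, so the regions on which the members were called all contain the last set and form a chain. They are also distinct. Indeed, once a pass on $H$ has begun, $U\cap T_H\subseteq\{v\}$ holds for all later sets in the list, so case (a) takes precedence for $H$. Thus a family has at most $L$ members. By Lemma~\ref{lem:correct}(i), it has at most $2L^2$ rounds with budget $j$.

Apart from the family of the last outermost pass, each family containing such a round has its head charged to a vertex of $Z$ of price at least $j/2$. The bound follows.
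\end{proof}

\begin{lemma}\label{lem:cost}
From any state, the expected cost of $\Clear(A,W)$ is at most $2L^{10}h(A)^\beta$.
\end{lemma}

\begin{proof}
Write $h=h(A)$ and use induction on $|A|$. If $J<2$, then $|T_A|\le M(A)\le8L^6h^a$, and the bound follows from \eqref{eq:exponents}. Assume that $J\ge2$.

\emph{The sample.} A token counts towards $M(B)$ only if $B$ contains its owner. Hence $\sum_{B\in F(A)}M(B)\le L\,M(A)$. By Lemma~\ref{lem:size},
\[
\sum_xc(x)\le\sum_{B\in F(A)}\ \sum_{s\le h(B)}s|S^B_s|\le9L^3M(A)\le72L^3h^{a+1}.
\]
Since $p_x\le c(x)/J^{\min\{1,\beta\}}$, the expected size of the sample is at most $72L^9h^{q\beta}$ by \eqref{eq:exponents}. By concavity, its expected cost is at most $L^{10}h^\beta$.

A vertex $x$ can lie in $Z$ only if no lower vertex was sampled. Therefore
\begin{equation}\label{eq:warm}
\E\sum_{x\in Z}p_x\le\sum_{x\in W}p_x\prod_{y\in W:\,f(y)<f(x)}(1-p_y)\le1,
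\end{equation}
because the middle sum is the probability that the sample is nonempty.

\emph{One round.} There are at most $L$ active regions. If $h(B')=j/2$, then $M(B')<j^{a+1}$, and Lemma~\ref{lem:size} gives $|S^{B'}_{j/2}|\le18Lj^a$. With Lemma~\ref{lem:cut}, this shows that a local probe with budget $j$ has size $O(L^2j^a)$ and cost $O(L^2j^\beta)$. A call in case (b) has $h(H)\le2j$, so by induction its expected cost is $O(L^{10}j^\beta)$, whatever happened before it. The work in case (c) is counted through the rounds of the inner call.

\emph{All rounds.} If the call is not stuck, then $c(x)<J$ for all $x\in Z$, and so $c(x)^\beta=J^\beta p_x$. Given the sample, Lemma~\ref{lem:rounds} bounds the number of rounds with each budget. Their expected cost is at most
\[
\sum_{j\le J}O(L^{13}j^\beta)\Bigl(1+\bigl|\{x\in Z:c(x)\ge j/2\}\bigr|\Bigr)
=O(L^{13}J^\beta)\Bigl(1+\sum_{x\in Z}p_x\Bigr).
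\]
By \eqref{eq:warm} and $J^\beta\le h^\beta/L^4$, the expectation of this quantity is $O(L^9h^\beta)$. This is at most $L^{10}h^\beta$, which closes the induction.
\end{proof}

\section{Proofs of the main theorems and corollaries}\label{sec:final}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:compute} and \ref{thm:speedup}, and of Corollary~\ref{cor:unique}]
Theorems~\ref{thm:walk}, \ref{thm:lower} and \ref{thm:upper} give
\begin{align*}
\KK_1&\le L^{11}\UU_1(G), & \UU_1(G)&=O(L^2\RR(G)), & \RR(G)&=O(L^{12}\KK_1),\\
\KK_2&\le L^{11}\UU_2(G), & \UU_2(G)&=O(L^2\QQ(G)), & \QQ(G)&=O(L^{12}\KK_2).
\end{align*}
So the three quantities in each row agree up to polylogarithmic factors. This proves Theorem~\ref{thm:main}. It also proves Corollary~\ref{cor:unique}, since Theorem~\ref{thm:lower} holds under the promise.

Computing $\KK_a$ takes at most $n$ applications of Lemma~\ref{lem:hub} and at most $nL$ applications of Lemma~\ref{lem:pack}. Each of the latter has at most $2n$ sources, with capacities of $O(\log n)$ bits. This proves Theorem~\ref{thm:compute}.

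The other two settings of Theorem~\ref{thm:upper} give $\QQ(G)=\widetilde O(\KK_1^{2/3})$ and $\RR(G)=\widetilde O(\KK_2^2)$. This proves Theorem~\ref{thm:speedup}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:expander}]
The upper bounds are those of \cite{Ald83,Aar06}. Choose $r=O(\varepsilon^{-1}\log n)$ so that after $r$ or more steps of simple random walk, from any start, every vertex has probability at most $2/n$. Put
\[
m=\bigl\lfloor(n/d)^{1/(a+1)}\bigr\rfloor\qquad\text{and}\qquad\theta=\bigl(d/(3r)\bigr)^{1/a}.
\]
At each of the times $\theta,2\theta,\dots,m\theta$, let the walker make a burst of $r$ random steps.

Given any history, the next burst comes within time $\theta$ and visits $x$ with probability at most $r/d=\frac13\theta^{-a}$. The later bursts come within time $m\theta$, and together they visit $x$ with probability at most $2rm/n\le\frac23(m\theta)^{-a}$. So the walk is $a$-unpredictable. Its duration $m\theta$ is $\widetilde\Omega(\sqrt{nd})$ for $a=1$ and $\widetilde\Omega(n^{1/3}d^{1/6})$ for $a=2$. Apply Theorem~\ref{thm:lower}.
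\end{proof}

\appendix

\section{Theorems from prior work}\label{app:prior}

The first result is the approximate max-flow min-cut theorem for vertex capacities, specialized to uniform demands on a set of terminals.

\begin{theorem}[\cite{LR99,FHL08}]\label{thm:fhl}
Let $H$ be a connected graph with at most $n$ vertices, and let $X$ be a nonempty set of its vertices. In expected polynomial time one can find one of the following:
\begin{enumerate}[(i)]
\item random $y$--$z$ paths $P^{y,z}$ for $y,z\in X$, with $|X|^{-1}\sum_{y,z}\Pr[x\in P^{y,z}]=O(\log n)$ for every vertex $x$;
\item a partition of the vertices into sets $Y,S,Z$, with no edge between $Y$ and $Z$, such that
\[
|S|<\min\{|X\cap(Y\cup S)|,\ |X\cap(Z\cup S)|\}.
\]
\end{enumerate}
\end{theorem}

The second is quantum minimum finding, amplified by repetition.

\begin{theorem}[\cite{DH96}]\label{thm:dh}
For $0<\delta\le1/2$, the minimum of $m$ oracle values can be found with probability at least $1-\delta$ using $O(\sqrt m\log(1/\delta))$ quantum queries.
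\end{theorem}

\section{Proofs of the flow lemmas}\label{app:flows}

\begin{proof}[Proof of Lemma~\ref{lem:hub}]
This is the flow version of \cite[Lemma 3.4]{LPS25}. We maintain a set $X\subseteq H$ such that all components of $G[H\setminus X]$ have at most $|H|/2$ vertices. Such a set is nonempty, since $H$ is connected. Start with $X=H$ and apply Theorem~\ref{thm:fhl} to $G[H]$ and $X$. In case (i), take $T_H=X$.

In case (ii), assume $|Y|\le|Z|$ and replace $X$ by $(X\cap Z)\cup S$. This set is smaller than $X$. Each component left by its removal lies in $Y$ or in $Z\setminus X$, so it has at most $|H|/2$ vertices. After fewer than $|H|$ replacements, case (i) occurs.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pack}]
Call a random path \emph{spread} if it contains each vertex with probability at most $1/k$. For a weight function $c$ on the vertices, $c(\cdot)$ also denotes the total weight of a set or a path.

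\emph{The packing.} For each source, consider flows along $X_i$--$T$ paths that have some value $\ell_i\le\gamma_i$ and carry at most $\ell_i/k$ through each vertex. Maximize $\sum_i\ell_i$ subject to the total flow through each vertex being at most $1$. This linear program has a formulation of polynomial size. Normalizing the flows of an optimal solution gives (i).

Let $c\ge0$ be optimal dual multipliers for the constraints on the total flow. By duality, the optimum equals $\|c\|_1$ plus the sum over sources of the largest possible value of $\ell_i(1-\E\,c(\pi_i))$, and the optimal solution attains each of these maxima. Each maximum is nonnegative, so $\|c\|_1\le\sum_i\ell_i$. Moreover,
\begin{equation}\label{eq:slack}
\text{if some spread $X_i$--$T$ path $\pi$ has $\E\,c(\pi)<1$, then $\ell_i=\gamma_i$.}
\end{equation}

\emph{The set $C$.} For a set $C$, let $\overline C\supseteq C$ consist of the vertices all of whose paths to $T$ in $G'$ meet $C$. Put $\phi=L/2$, and choose $C$ to maximize $\phi\,c(\overline C)-|C|$. This is a minimum cut computation, with supply $\phi\,c(x)$ and capacity $1$ at each vertex $x$.

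The maximum is nonnegative, so $|C|\le\phi\|c\|_1$. If a set $C'$ meets all $C$--$T$ paths, then $\overline{C'}\supseteq\overline C$, and hence $|C'|\ge|C|$. Menger's theorem now gives (ii).

\emph{Unsaturated sources.} Every path to $T$ in $G'-C$ lies in $G''=G'-\overline C$. Suppose that no set of fewer than $k$ vertices meets all $X_i$--$T$ paths in $G''$. We show that $i$ is saturated, which proves (iii).

By Menger's theorem, $G''$ has a spread $X_i$--$T$ path. By duality, the least value of $\E\,c(\pi)$ over such paths is
\[
\max_{w\ge0}\ \bigl(D_w-\|w\|_1/k\bigr),
\]
where $D_w$ is the least $(c+w)$-weight of an $X_i$--$T$ path in $G''$. Fix $w$ and put $\omega=\|w\|_1/k$. By \eqref{eq:slack}, it suffices to prove $D_w\le\omega+3/4$.

Let $d(x)$ be the least $(c+w)$-weight of an $X_i$--$x$ path in $G''$. For $0\le r<D_w$, define
\[
Y_r=\{x:d(x)\le r\},\qquad C_r=\{x:d(x)-c(x)-w(x)\le r<d(x)\}.
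\]
The set $C_r$ meets every path in $G''$ from $X_i\cup Y_r$ to $T$. Hence $|C_r|\ge k$. Also $\overline{C\cup C_r}\supseteq\overline C\cup Y_r\cup C_r$, so the choice of $C$ gives $|C_r|\ge\phi\,c(Y_r\cup C_r)$.

Put $\psi(r)=\int_0^r|C_t|\,dt-\|w\|_1$. A vertex $x$ lies in $C_t$ for an interval of values of $t$ of length at most $c(x)+w(x)$, and $C_t\subseteq Y_r\cup C_r$ for $t\le r$. Thus
\[
\psi(r)\le c(Y_r\cup C_r)\le|C_r|/\phi\le n.
\]
It follows that $\psi'(r)=|C_r|\ge\max\{k,\phi\,\psi(r)\}$ outside a finite set of points. If $D_w>\omega+3/4$, then $\psi(\omega+1/2)\ge k/2$, and therefore $\psi(\omega+3/4)\ge\frac12e^{\phi/4}>n$. This contradiction completes the proof.
\end{proof}

\end{document}
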